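\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Def}{Def}
\def\O{\mathcal O}
\def\P{\mathbb P}
\def\RG{\mathrm R\Gamma}
\def\M{\mathfrak M}
\def\J{\mathcal J}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\Y{\mathcal Y}
\def\gm{\mathbb G_{\mathrm m}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}

\begin{document}
\title[Hecke correspondences and deformations]{Hecke correspondences on moduli
spaces of sheaves on smooth surfaces, and an application to deformations}
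\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D20, 14J60, 14D15, 14F08, 53D17}
\keywords{Surface, moduli of sheaves, Hecke correspondence, deformation,
Hochschild cohomology, Poisson structure}

\begin{abstract}
We prove an analogue of the Narasimhan--Ramanan theorem for every smooth complex
projective surface and every rank $r\geq2$. In a range of degrees that grows with
$c_2$, the tangent cohomology of the moduli space of stable sheaves is computed by
the Hochschild cohomology of the surface. It follows that for large $c_2$ a compact
moduli space of stable sheaves on a surface of general type has the same Kuranishi
space as the surface. On a rational Poisson surface, its deformations are exactly
those coming from noncommutative deformations of the surface.
\end{abstract}
\maketitle

A moduli space of sheaves on a variety deforms when the variety does, and one would
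like to know whether it has any other deformations. For curves the answer is the
theorem of Narasimhan and Ramanan \cite{NR}: the moduli space of stable bundles with
fixed determinant, of degree prime to the rank, has the same deformations as the curve.

For a surface $S$ the question has been studied mostly in rank one, that is, for the
Hilbert scheme of points. Fantechi \cite{Fa} showed that if $S$ is of general type,
the Hilbert scheme has the same deformations as $S$. Hitchin \cite{Hi} showed that a
Poisson structure on $S$ gives an additional one. Ran \cite{Ran} resolved the
incidence stratification along a smooth anticanonical curve, and deduced that the
Poisson deformations of the Hilbert scheme are unobstructed. The additional deformations
are explained by the Hochschild cohomology $HH^*(S)$, through the Fourier--Mukai functor
of the universal ideal; see \cite{KS}, \cite{BFR}, and also \cite{BFK}.
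In higher rank, K3 and abelian surfaces are accessible through symplectic geometry
(for the functor in the K3 case see \cite{Ad}, \cite{MM}). It is also known that the
expected answer fails for some small moduli spaces on the plane \cite{Re}, \cite{BB}.

In this paper we answer the question for all surfaces and all ranks $r\geq 2$, when
$c_2$ is large. Let $M$ be the moduli space with fixed determinant and $E$ the
universal sheaf. We show that the natural map
\[HH^*(S)\otimes H^*(M,\O_M)\to\Ext^*_{S\times M}(E,E)\]
is an isomorphism in a range of degrees tending to infinity with $c_2$
(Theorem \ref{main}). When all semistable sheaves are stable, the space of
first-order deformations of $M$ is therefore
\[H^1(T_S)\ \oplus\ H^0(\wedge^2T_S)\ \oplus\ H^0(T_S)\otimes H^1(\O_M).\]
We also control obstructions. This determines the whole deformation space for
surfaces of general type and for rational Poisson surfaces; see Corollaries
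\ref{general} and \ref{poisson}.

Like that of \cite{NR}, the proof plays the two projections of a Hecke correspondence
against each other. We modify sheaves along curves, a tool that O'Grady \cite{OG}
used to study large $c_2$. If the curve and the quotient sheaf on it are fixed, the
virtual fibre dimensions of the two projections have negative sum. So we let both
vary. The fibres are then degeneracy loci over a relative compactified Jacobian.
We show that they have a Lefschetz property, in the spirit of Fulton and
Lazarsfeld \cite{FL}.

We start in \S\ref{jac} with a vanishing result on a single compactified Jacobian.
In \S\ref{count} we choose the family of curves and show that its degenerate members
can be ignored. The two projections are treated in \S\ref{first} and \S\ref{second},
and the main result is proved in \S\ref{result}.

We work over $\mathbb C$. We fix a smooth connected projective surface $S$ with
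canonical bundle $K$, a very ample divisor $H$, an integer $r\geq2$ and a line
bundle $\Lambda$. Functors applied to complexes are derived. Applied to families,
$\RG(S,-)$ and $\RHom_S$ denote direct images along $S$. For a family $Q$ of pure
one-dimensional sheaves, $Q^*=Q^\vee[1]$ is again such a family.

\section{Vanishing on a compactified Jacobian}\label{jac}
Let $C\subset S$ be an integral curve of arithmetic genus $g$, whose normalization
$C^\nu$ has genus $g-\delta$. Let $X$ parametrize the torsion-free sheaves of rank one
and given degree on $C$. It is an integral local complete intersection of dimension
$g$ \cite{AIK}. Let $Q$ be the universal sheaf. For a smooth point $p\in C$ let
$Q_p$ be the line bundle on $X$ given by its fibres at $p$, and normalize $Q$ so that
one $Q_p$ is trivial.

The group $\Pic^0(C)$ acts on $X$ by translations $t_\alpha$, and
$t_\alpha^*Q\simeq Q\otimes\alpha$. Put
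\[\theta=\det\RG(S,Q)^{-1},\qquad P_\alpha=t_\alpha^*\theta\otimes\theta^{-1}.\]
If $\alpha=\O(\sum n_ip_i)$ with $p_i$ smooth, then $P_\alpha=\bigotimes Q_{p_i}^{-n_i}$.
We say that a complex $\F$ on $X$ has \emph{level} $s$ if
$t_\alpha^*\F\simeq\F\otimes P_\alpha^s$ for every $\alpha$.

The dualizing sheaf $\omega_X$ has level $0$. So do the restrictions of $Q$ and $Q^*$ to
$\{p\}\times X$, for any $p\in S$. If $A\in D^b(S)$ has rank $s$, then
$\det\RG(S,A\otimes Q)^{-1}$ has level $s$, because the class of $A$ is a combination
of line bundles and points. By Serre duality the same holds with $Q^*$ in place of $Q$.

\begin{prop}\label{level}
Let $T$ be a variety and $\F\in D^{\leq0}(T\times X)$ a coherent complex whose
restriction to each $\{p\}\times X$ has level $s>0$. Then the direct image of $\F$
on $T$ lies in $D^{\leq\delta}$.
\end{prop}
\begin{proof}
By base change and Nakayama's lemma we may assume that $T$ is a point, and then that
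$\F$ is a sheaf. Its reduced support $Z$ is invariant. We show by induction on
$\dim Z$ that
\[H^i(\F)=0\quad\text{for } i>w:=\dim Z-(g-\delta).\]
Filtering by the powers of the ideal of $Z$, we may assume that $\F$ is an
$\O_Z$-module. Let $f:\tilde Z\to Z$ be an equivariant resolution and $\tilde\F$ the
underived pullback of $\F$.

The double dual of the pullback of $Q$ to $C^\nu\times\tilde Z$ is a line bundle.
It defines an equivariant morphism $\psi:\tilde Z\to\Pic(C^\nu)$, which maps each
component onto a component, with fibres of dimension at most $w$. By the formula for
$P_\alpha$, we have $f^*P_\alpha=\psi^*(t_\alpha^*\Theta\otimes\Theta^{-1})$, where
$\Theta$ is the theta bundle of $C^\nu$. Thus $R^j\psi_*\tilde\F\otimes\Theta^{-s}$ is a
homogeneous bundle. It is therefore an iterated extension of numerically trivial line
bundles \cite{Mu}, and $R^j\psi_*\tilde\F$ has no higher cohomology. Hence
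$\RG(\tilde\F)\in D^{\leq w}$.

The cohomology sheaves of the cone of $\F\to Rf_*\tilde\F$ have level $s$. The one in
degree $j\geq0$ has support of dimension at most $\dim Z-j-1$, and the one in degree
$-1$ has support of dimension less than $\dim Z$. By induction the cone has
cohomology in degrees at most $w-1$. The assertion follows.
\end{proof}

The complexes to which we apply this are unchanged when $Q$ is tensored with a line
bundle from $X$. So the normalization of $Q$ will play no role.

\section{Sheaves on moving curves}\label{count}
Let $\M$ be the stack of Gieseker semistable sheaves of rank $r$ with determinant
isomorphic to $\Lambda$ and $c_2=c$. Call a torsion-free sheaf $E$ of rank $r$
\emph{$a$-stable} if $\mu(F)<\mu(E)-a$ for all $F\subset E$ with
$0<\operatorname{rk}F<r$. We use the following known facts.
\begin{enumerate}
\item[(A)] For $c\gg0$, $\M$ is an irreducible local complete intersection of the
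expected dimension. Given $a$ and a line bundle $L$, consider the sheaves $E$ that are
not $a$-stable or have a nonzero traceless map $E\to E\otimes L$. Their codimension in
$\M$ tends to infinity with $c$. See \cite{OG}, \cite{GL}, \cite[\S4.A, Ch.~9]{HL}.
\item[(B)] For every $c$, the stable locus exceeds the expected dimension by at most a
constant independent of $c$ \cite[\S4.5]{HL}. The quotients of length $\ell$ of a
bundle of rank $r$ form a family of dimension $(r+1)\ell$ \cite[\S6.A]{HL}.
\end{enumerate}
For a one-dimensional sheaf $T$, write $[T]$ for its Fitting support and put
$\mu(T)=\chi(T)/(H\cdot[T])$. Semistable $T$ with $H\cdot[T]$ bounded form a bounded
family up to twisting by multiples of $H$ \cite{Si}.

Fix an integer $N$. We shall choose, in this order, sufficiently large integers
\[\ell_0,\ a_0;\qquad \delta_0;\qquad m;\qquad a;\qquad c.\]
Constants implied by $O(\cdot)$ depend only on $S,H,r,\Lambda$. Those implied by
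$O_N(\cdot)$ may also depend on $N,\ell_0,a_0$.

Let $C\in|mH|$ have arithmetic genus $g$ and degree $h=H\cdot C$. For an integer
$\chi$ put
\[k=\Lambda\cdot C-r\chi,\qquad k'=C^2+rK\cdot C-k.\]
Choose $\chi\equiv1\pmod h$ with $g-(r+1)h<k'\leq g-h$. Since $C^2=2g+O(m)$, we have
$k=g+O(m)$. So there is a positive integer $\beta=O(1)$ such that $n:=g+\beta m$
satisfies
\begin{equation}\label{room}
n-k\geq m,\qquad g-k'\geq m.
\end{equation}
Let $B\subset|mH|$ be a general linear subspace of dimension $\beta m$. Let
$B^\circ\subset B$ be the open set of integral curves with $\delta\leq\delta_0$.

\begin{lem}\label{curves}
There is $d_0=O(1)$ such that the following hold for $m\gg0$.
\begin{enumerate}
\item[(i)] Each nonintegral $C\in B$ is of the form $C'+D$ with $C'$ integral and
$H\cdot D\leq d_0$. Those with $H\cdot D=d$ have codimension at least $md-O(1)$.
\item[(ii)] The curves in $B$ with a point of multiplicity $e$ have codimension at
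least $e(e+1)/2-2$. In particular $e=O(\sqrt m)$.
\item[(iii)] The integral curves outside $B^\circ$ have codimension greater than
$\delta_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By repeated restriction to a smooth member of $|H|$, a line bundle of degree $d>0$ has
at most $d^2/(2H^2)+O(d)$ independent sections. So the curves $C_1+C_2$ with degrees
$d_1\leq d_2$ have codimension at least
\[d_1d_2/H^2-O(m)\geq d_1m/2-O(m)\]
in $|mH|$. For suitable $d_0$, no member of $B$ is then a sum of two curves of degree
greater than $d_0$. This gives the shape of $C$ in (i). The curves $D$ form a bounded
family, and containing one of them imposes $md+\chi(\O_D)$ conditions. This proves (i).
Part (ii) holds because $mH$ generates $m$-jets. Finally $mH$ is $\delta_0$-very ample,
so all curves in a general $\P^{\delta_0}\subset|mH|$ have geometric genus at least
$g-\delta_0$ \cite[Prop.~2.1]{KST}. This gives (iii).
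\end{proof}

Since $\chi$ is prime to $h$, the semistable sheaves $Q$ with $[Q]\in B$ and
$\chi(Q)=\chi$ have a fine projective moduli space. Its part $\J^\circ$ over $B^\circ$
is the relative compactified Jacobian, which is flat over $B^\circ$ \cite{AIK}.
Thus $\J^\circ$ is an integral local complete intersection of dimension $n$. Let $\J$
be its closure and $\pi:\J\to B$ the support map.

Let $\M_0\subset\M$ be the open substack of $a$-stable sheaves with
$\Hom(E,E\otimes K(mH))_0=0$. It is smooth.

\begin{lem}\label{tangent}
Let $T$ be a pure one-dimensional sheaf such that $|mH-[T]|$ is nonempty. Write
$[T]=C'+D$, where $C'$ is zero or an integral curve not contained in $D$. The stack of
pairs $(E,[u])$ with $E\in\M_0$ and $[u]\in\P\Hom(E,T)$ has dimension at most
\[\dim\M+\chi(E,T)-1+h^1(\O_S)+h^0(K(D))+\ext^1(E,\coker u)\]
at the point $(E,[u])$.
\end{lem}
\begin{proof}
We have $\Ext^2(E,T)=0$. Counting tangent vectors, it suffices to bound the cokernel of
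$\Ext^1(E,E)_0\to\Ext^1(E,T)$ by the last three terms. Factoring this map through
$\Ext^1(E,E)$ and $\Ext^1(E,\operatorname{im}u)$ gives the bound
\[h^1(\O_S)+\ext^2(E,\ker u)+\ext^1(E,\coker u).\]
The middle group is dual to $\Hom(\ker u,E\otimes K)$. As $E(-[T])\subset\ker u$, this
embeds in $\Hom(E,E\otimes K([T]))=H^0(K([T]))$. At the generic point of $C'$ the sheaf
$T$ has length $1<r$, so $\ker u$ is not contained in $E(-C')$. Hence the sections in
the image vanish on $C'$.
\end{proof}

\begin{lem}\label{generic}
For suitable $\ell_0,a_0$, independent of $\delta_0,m,a$, and for $c\gg0$, there is an
open substack $\M_1\subset\M_0$ whose complement in $\M$ has codimension at least $N$
and whose members $E$ have the following properties.
\begin{enumerate}
\item[(i)] $E$ has colength at most $\ell_0$ in its double dual $\tilde E$.
\item[(ii)] $\Hom(E,T)=0$ for all semistable $T$ with $H\cdot[T]\leq rd_0$ and
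$\mu(T)<-a_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By (A) it suffices to work in $\M_0$. By (B), the sheaves of colength $\ell$ have
codimension at least $2r\ell-(r+1)\ell-O(1)$. This gives $\ell_0$. If (ii) fails, then
$E$ surjects onto some $T$ as in (ii). Such $T$ have $O(1)$ moduli, and
$\chi(E,T)\leq-ra_0+O(1)$. By Lemma \ref{tangent} these $E$ have codimension at least
$ra_0-O(1)$. This gives $a_0$.
\end{proof}

On $\M\times\J$ put
\[V=\RHom_S(E,Q).\]
This is a perfect complex of amplitude $[0,1]$ and rank $-k$. Let $\P(V)$ be its
derived projectivization, whose points are the triples $(E,Q,[u])$ with
$0\neq u:E\to Q$. If locally $V=[V^0\to V^1]$, then $\P(V)$ is the derived zero locus of
a section of $V^1(1)$ on the bundle of lines $\P(V^0)$. Its virtual dimension is
$v=\dim\M+n-k-1$.

\begin{prop}\label{dimension}
For suitable $\delta_0$ and $m\gg0$, we have $\dim(\J\setminus\J^\circ)\leq n-N$, and
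the part of $\P(V)$ over $\M_1\times(\J\setminus\J^\circ)$ has dimension at most $v-N$.
\end{prop}
\begin{proof}
Stratify $B\setminus B^\circ$ by the maximal multiplicity $e$ and by $d=H\cdot D$, where
$D=0$ for integral curves. Let $C$ lie in a stratum of codimension $\gamma$, and let
$\J_C$ be the fibre of $\pi$. Let $\epsilon$ be the maximum of $\ext^1(E,R)$, where
$R=\coker u$, over all points of $\P(V)$ above $\M_1\times\J_C$. By Lemma
\ref{tangent} it suffices to make
\begin{equation}\label{net}
\gamma+g-\dim\J_C-\epsilon
\end{equation}
as large as we please.

A minimal local presentation matrix of $Q$ has the equation of $C$ as its determinant.
So $Q$ and $R$ need at most $e$ generators at any point $z$, that is,
$\ext^2(\O_z,R)\leq e$. By Lemma \ref{generic}(i),
\[\ext^1(E,R)\leq h^1(\tilde E^\vee\otimes R)+\ell_0e.\]
If $C$ is integral, then $\dim\J_C\leq g$ and $R$ has finite length. By Lemma
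\ref{curves}, \eqref{net} is at least $\max\{\delta_0,\,e(e+1)/2-2\}-\ell_0e$. This is
large for all $e$ when $\delta_0$ is large.

Now let $C=C'+D$ with $d>0$. Filter $Q$ by the Harder--Narasimhan filtration of its
maximal subsheaf supported on $D$, followed by the quotient $Q'$, which has rank one on
$C'$. The sheaf $Q'$ has $p_a(C')$ moduli and the other factors have $O(1)$. If the
factor $A'$ precedes the factor $A$, their extensions add at most
\[-\chi(A,A')+\ext^2(A,A')=[A]\cdot[A']+\hom(A',A\otimes K)\]
to the dimension of the stack of filtered sheaves. For $A=Q'$ the last term is zero.
Otherwise $\mu(A')>\mu(A)$, and the last term is zero unless the slopes differ by $O(1)$,
in which case it is $O(1)$. Thus
\[\dim\J_C\leq p_a(C')+C'\cdot D+O(1)=g+O(1).\]

Next, $k=g+O(m)$ gives $\mu(Q)=-m/(2r)+O(1)$, which is less than $-a_0$. By Lemma
\ref{generic}(ii) and the semistability of $Q$, the image of $u$ is not supported on
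$D$. Hence the pure quotient of $R$ is an $\O_D$-module of degree at most $d$. Its
Harder--Narasimhan factors $T$ have $\mu(T)\geq\mu(Q)$, so
\[-\chi(E,T)\leq (H\cdot[T])\,m/2+O(1).\]
Again by Lemma \ref{generic}(ii), the pure quotients of $\tilde E|_D$ have slope at
least $-a_0$. So the sheaves $\tilde E|_D$ lie in a bounded family independent of $m$
and $c$. It follows that $H^0(\tilde E^\vee\otimes T)$ or $H^1(\tilde E^\vee\otimes T)$
vanishes unless $\mu(T)=O_N(1)$, in which case both have dimension $O_N(1)$. Therefore
$h^1(\tilde E^\vee\otimes R)\leq md/2+O_N(1)$. By Lemma \ref{curves}, \eqref{net} is at
least $md/2-O_N(\sqrt m)$, which is large when $m$ is.
\end{proof}

\section{The first projection}\label{first}
From now on we assume $m>N+\delta_0+5$. We call a complex \emph{negligible} if its
cohomology vanishes in degrees at most $N-\kappa$. Here $\kappa$ is an absolute
constant, which may increase from one statement to the next.

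For $G\in D(S)$ put
\[\Phi(G)=\RG(S,E\otimes G)\in D(\M),\qquad\Psi(G)=\RG(S,Q\otimes G)\in D(\J).\]
In this section and the next, $G_1,G_2\in\{\O,\O(H),\O(2H)\}$.

For any perfect complex $V$ of amplitude $[0,1]$ and rank $-k\leq0$, with projection $p$
from $\P(V)$, there is an Eagon--Northcott triangle \cite[Thm.~5.6]{Ji}
\begin{equation}\label{EN}
\Sym^j(V^\vee)\to p_*\O(j)\to\det V\otimes\Sym^{k-j}V\,[k+1],
\end{equation}
where negative symmetric powers are zero. The Lefschetz property we need says that the
third term can be ignored. Put $A_0=\Psi(G_1)\otimes\Psi(G_2)^\vee$ and
$A_1=\Psi(G_1)$, and
\begin{align*}
\mathcal E_0&=A_0\otimes\det V\otimes\Sym^kV\,[k+1],\\
\mathcal E_1&=A_1\otimes\Phi(G_2)^\vee\otimes\det V\otimes\Sym^{k-1}V\,[k+1].
\end{align*}

\begin{prop}\label{lefschetz}
For suitable $a\geq2h$ and $c\gg0$, the complexes $\RG(\M_1\times\J^\circ,\mathcal E_j)$,
$j=0,1$, are negligible.
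\end{prop}
\begin{proof}
Let $\omega^\bullet$ be the dualizing complex of $\J$, and let
$\omega=\mathcal H^{-n}(\omega^\bullet)$ and
$\O'=R\mathcal Hom(\omega,\omega^\bullet)[-n]$. Then $\O'=\O$ on $\J^\circ$. We show that
in degrees $i\leq N-\kappa$ the restriction map
\begin{equation}\label{res}
H^i(\M_1\times\J,\mathcal E_j\otimes\O')\to H^i(\M_1\times\J^\circ,\mathcal E_j)
\end{equation}
is both surjective and zero.

Recall that if $\F\in D^{\leq0}$ is coherent, the local cohomology of its Grothendieck
dual along a closed set $Z$ vanishes in degrees less than
$-\dim(Z\cap\operatorname{supp}\F)$. Take $Z=\M_1\times(\J\setminus\J^\circ)$. By
Proposition \ref{dimension}, the local cohomology of $\O'$ along $Z$ is negligible.
Locally, let $\mathrm{Kos}$ be the Koszul complex of $\P(V)$ in $\P(V^0)$. Then
$\mathrm{Kos}^\vee\otimes\omega$ lies in degrees at most $\operatorname{rk}V^1$ and is
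supported on $\P(V)$. So the local cohomology of $\mathrm{Kos}\otimes\O'$ over $Z$
vanishes in degrees less than $v-\dim p^{-1}(Z)$, a number which is at least $N$. By
\eqref{EN}, the local cohomology of $\mathcal E_j\otimes\O'$ along $Z$ is negligible.
Hence \eqref{res} is surjective.

To show that it is zero, put $t=k-j$ and replace $\Sym^tV$ by $V^{\otimes t}$, of which
it is a summand. The class of $E$ in $K(S)$ is that of $\O^{r-1}\oplus\Lambda$ minus a
zero-cycle of degree $c$. For a point $z$ we have $\det\RHom_S(\O_z,Q)=\pi^*\O_B(1)$.
So, up to a line bundle from $\M_1$,
\[\det V=L^{-1}\otimes\pi^*\O_B(-c),\qquad
L=\det\RHom_S(\O^{r-1}\oplus\Lambda,Q)^{-1}.\]
Also $V^\vee=\RG(S,E\otimes Q^*\otimes K)[1]$. Consider the complex
\[\G=\pi_*\bigl(\omega\otimes L\otimes A_j^\vee\otimes(Q^*\otimes K)^{\boxtimes t}\bigr)
\in D^b(S^t\times B).\]
It does not depend on $E$, $a$ or $c$. For any $\G'\in D^b(S^t\times B)$ define
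\[\mathcal T(\G')=R\mathcal Hom\bigl(\RG(S^t,E^{\boxtimes t}\otimes\G')\otimes\O_B(c)[t+n],
\ \omega_B[\dim B]\bigr)\]
on $\M_1\times B$. By Grothendieck duality, the direct image of
$\O'\otimes A_j\otimes\det V\otimes V^{\otimes t}$ on $\M_1\times B$ is
$\mathcal T(\G)$, up to a line bundle from $\M_1$.

The complex $A_j^\vee$ is a product of at most two factors of the form
$\RG(S,Q\otimes G)$ or $\RG(S,Q^*\otimes G)[1]$, with $G$ a line bundle. Each of these is
a direct image along a curve. On the fibres over $B^\circ$ the bundle $L$ has level $r$.
So Proposition \ref{level} shows that $\G$ lies in $D^{\leq\delta_0+2}$ over $B^\circ$.
Put $\G'=\tau_{\leq\delta_0+2}\G$. The map $\mathcal T(\G)\to\mathcal T(\G')$ is an
isomorphism over $B^\circ$. Thus \eqref{res} factors through the cohomology of
$\mathcal T(\G')[k+1]$ on $\M_1\times B$, tensored with a complex from $\M_1$ of
amplitude $[-2,0]$. It remains to show that this cohomology is negligible.

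Choose a left resolution of $\G'$, in degrees at most $\delta_0+2$, by finite sums of line
bundles $\O(-sH)^{\boxtimes t}\boxtimes\O_B(-s)$. Only finitely many terms, and so finitely
many $s$, can affect the cohomology below in nonnegative degrees. Choose $a$ so large
that every $a$-stable $E$ has
\[H^2(E(-sH))=\Hom(E,K(sH))^\vee=0\]
for these $s$, and take $c\geq s$. Each factor $S$ then contributes cohomology in degrees
at most $1$, and $B$ contributes in degree $0$. So for every $E\in\M_1$,
\[\RG\bigl(S^t\times B,\ E^{\boxtimes t}\otimes\G'\otimes\O_B(c)\bigr)
\in D^{\leq t+\delta_0+2}.\]
By duality on $B$, the direct image of $\mathcal T(\G')[k+1]$ on $\M_1$ is a perfect
complex with amplitude in degrees at least $n-k-\delta_0-3$. By \eqref{room} this number
exceeds $N$.
\end{proof}

\section{The second projection}\label{second}
A nonzero map $u:E\to Q$ need not be surjective, so its fibre $E'$ need not be a sheaf.
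We therefore enlarge the correspondence. Call a perfect complex on $S$
\emph{admissible} if it has amplitude $[-1,1]$ and is a vector bundle of rank $r$ in
degree $0$ outside a finite set. Equivalently, $\mathcal H^0$ is torsion-free of rank $r$,
$\mathcal H^1$ has finite length, and there is no other cohomology. The dual of an
admissible complex is admissible.

Let $\Y$ be the derived stack of triangles
\[E'\to E\to Q,\qquad Q\in\J^\circ,\]
where $E,E'$ are admissible, $\det E\simeq\Lambda$, $c_2(E)=c$, and $\mathcal H^0(E')$ is
$h$-stable. We use the derived stack of perfect complexes \cite{TV}, and we fix the
determinant by base change along the map from $B\gm$ to the derived Picard stack given by
$\Lambda$. By (A), this gives $\M$ its classical structure.

The stability condition is open. Indeed, if $E'=[W^{-1}\to W^0\to W^1]$, the subsheaves of
$\mathcal H^0(E')$ are the subsheaves of $W^0/W^{-1}$ that map to zero in $W^1$. As
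$W^0/W^{-1}$ varies in a flat family, the usual argument with Quot schemes applies
\cite[\S2.3]{HL}. The stack $\Y$ is quasi-smooth, because Serre duality gives
$\Ext^{>2}(E,E)=0$ and $\Ext^{>1}(E,Q)=0$.

Let $Y\subset\Y$ be the open substack where $E$ is a sheaf, and $Y'\subset\Y$ the one
where $E'^\vee$ is a sheaf. Outside a finite set we have $E(-C)\subset E'\subset E$. So
$E$ is slope stable if $\mathcal H^0(E')$ is $h$-stable, and $\mathcal H^0(E')$ is
$h$-stable if $E$ is $2h$-stable. If $E$ is a torsion-free sheaf, then $E'$ is admissible
exactly when $u\neq0$. Hence $Y$ is open in the stack of nonzero maps $E\to Q$ over
$\M\times\J^\circ$, and contains the whole part $Y_1$ of that stack over
$\M_1\times\J^\circ$.

Dualizing gives a triangle $E^\vee\to E'^\vee\to Q^*$. So $Y'$ is the stack of \emph{all}
nonzero maps $E'^\vee\to Q^*$ over $\M'\times\J^\circ$, where $\M'$ is an open substack of
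a stack of stable sheaves. By (A), $\M'$ is classical for $c\gg0$.

On $\Y$ consider the perfect complex
\[\F=\Psi(G_1)\otimes\RG(S,E'\otimes G_2)^\vee.\]
The next lemma is an instance of the weight argument of Teleman \cite{Te} and
Halpern-Leistner \cite{Ha}.

\begin{lem}\label{flop}
The restriction maps from $\RG(\Y,\F)$ to $\RG(Y,\F)$ and to $\RG(Y',\F)$ are isomorphisms.
\end{lem}
\begin{proof}
Stratify $\Y\setminus Y$ by the length $\ell\geq1$ of $\mathcal H^1(E)$. There are finitely
many strata, by Bogomolov's inequality for $\mathcal H^0(E)$. Give the $\ell$-th stratum
$\mathcal S$ the derived structure of the stack of points of $\Y$ together with a triangle
\[F\to E\to T[-1],\]
where $F$ is a torsion-free sheaf and $T$ has length $\ell$. It is closed in the open
substack where the length is at most $\ell$. Its normal complex is
$\mathcal N=\RHom_S(F,T)$, of rank $r\ell$.

Let $\mathcal Z$ be the stack of the graded data $(F\to Q,\,T)$, and let $F'$ be the fibre
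of $F\to Q$. A point of $\mathcal S$ over these data is the same as an extension $E'$ of
$T[-1]$ by $F'$. Thus $\mathcal S$ is the total space of
$\mathcal W=\RHom_S(T[-1],F')[1]$ over $\mathcal Z$. This complex has amplitude $[-1,1]$, so
$\mathcal S$ is quasi-smooth. The relative dualizing complex of $\mathcal S$ in $\Y$ is
therefore $\det\mathcal N[-r\ell]$.

The derived infinitesimal neighbourhoods of $\mathcal S$ give an exhaustive increasing
filtration on the local cohomology of $\F$ along $\mathcal S$. Its graded pieces are
\[\RG(\mathcal S,\ \F\otimes\det\mathcal N\otimes\Sym^j\mathcal N)[-r\ell],\qquad j\geq0;\]
see \cite[Ch.~9, \S5]{GR}. Now $\gm$ acts centrally on the objects of $\mathcal Z$ by
scaling $T$. It acts trivially on the determinant, since $T$ has rank $0$. The complex
$\mathcal N$ has weight $1$, and the direct image $\Sym\mathcal W^\vee$ of $\O_{\mathcal S}$
has weights $\geq0$. On $\mathcal S$, the complex $\F$ is an extension of complexes pulled
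back from $\mathcal Z$, of weights $0$ and $-1$. So all weights that occur are at least
$r\ell-1>0$, and every graded piece is zero. This proves the assertion for $Y$.

For $Y'$, apply the same argument to the dual triangle, with $T=\mathcal H^1(E'^\vee)$.
The weights of $\F$ are then $0$ and $1$.
\end{proof}

\begin{prop}\label{vanish}
The complex $\RG(Y,\F)$ is negligible.
\end{prop}
\begin{proof}
By Lemma \ref{flop} we may work on $Y'$. Put $V'=\RHom_S(E'^\vee,Q^*)$. It has amplitude
$[0,1]$, and by Riemann--Roch its rank is $-\chi(Q,E')=-k'$. The stack $Y'$ is the
$\gm$-torsor of $\O(-1)$ over $\P(V')$. Under the scalar automorphisms of $E'^\vee$, the
complex $\F$ has weight $1$ and the direct image of $\O(j)$ has weight $j$. So only $j=-1$
contributes. By \eqref{EN}, with $t=k'+1$,
\[\RG(Y',\F)=\RG(\M'\times\J^\circ,\ \F\otimes\det V'\otimes\Sym^tV')[t].\]

Fix a point of $\M'$ and a curve $C\in B^\circ$ with compactified Jacobian $X$. The complex
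$\RG(X,\Psi(G_1)\otimes\det V'\otimes V'^{\otimes t})$ is dual to
\[\RG\Bigl(S^{t+1}\times X,\ \omega_X\otimes(\det V')^{-1}\otimes
(G_1^\vee\otimes K\otimes Q^*)\boxtimes(E'^\vee\otimes K\otimes Q)^{\boxtimes t}
\Bigr)[g+t+1].\]
The line bundle $(\det V')^{-1}$ has level $r$. By Proposition \ref{level}, the direct
image on $S^{t+1}$ of the complex in parentheses lies in $D^{\leq\delta_0}$. It is
supported on $C^{t+1}$. So the displayed complex lies in $D^{\leq\delta_0-g}$.

Hence the direct image of $\F\otimes\det V'\otimes\Sym^tV'[t]$ on $\M'\times B^\circ$ is
perfect, with amplitude in degrees at least $g-k'-\delta_0-3$. By \eqref{room} this number
exceeds $N$. Since $\M'$ is classical, the proposition follows.
\end{proof}

\section{The universal sheaf and deformations}\label{result}
We can now prove the main result. Let $\Phi^R$ be the right adjoint of $\Phi$. The functor
$\Phi^R\Phi$ has a kernel $\mathcal P$ on $S\times S$, the direct image of
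$E\boxtimes(E^\vee\otimes K[2])$. It has coherent cohomology, because $\M$ has a projective
good moduli space. The unit of adjunction and the action of $\RG(\O_\M)$ give a map
\[\eta:\O_\Delta\otimes\RG(\M,\O_\M)\to\mathcal P.\]

\begin{thm}\label{main}
Let $S$ be any smooth complex projective surface, and fix $H$, $\Lambda$ and $r\geq2$. For
every $i_0$ there is $c_0$ such that for $c\geq c_0$ the cone of $\eta$ lies in
$D^{>i_0}(S\times S)$. Consequently the natural map
\[\bigoplus_{p+q=i}HH^p(S)\otimes H^q(\M,\O_\M)\to\Ext^i_{S\times\M}(E,E)\]
is an isomorphism for $i\leq i_0$.
\end{thm}
\begin{proof}
The second assertion follows from the first by applying $\RHom(\O_\Delta,-)$. As $N$ is
arbitrary, it suffices to show that $\cone(\eta)$ is negligible. For $G_2$ perfect and $G$
quasi-coherent on $S$, put
\[\mathsf C(G_2,G)=\cone\bigl(\RHom(G_2,G)\otimes\RG(\O_\M)\to\RHom(\Phi G_2,\Phi G)\bigr).\]
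The complexes $\mathsf C(\O_x,\O_y)$ are, up to a fixed shift, the derived fibres of the
perfect complex $\cone(\eta)$. So we must show that they are negligible.

Restrict $\Psi$ to $\J^\circ$. Let $\Psi^R$ be its right adjoint, which has kernel
$Q^\vee\otimes K[2]$, and put $\mathcal R=\Psi^R\Psi$. Let $G_1,G_2$ be as in
\S\ref{first}. The evaluation map $V\otimes\Phi(G_2)\to\Psi(G_2)$ defines a complex
\[\Xi=\Psi(G_1)\otimes\cone\bigl(\Psi(G_2)^\vee\to V^\vee\otimes\Phi(G_2)^\vee\bigr)\]
on $\M\times\J^\circ$. By Serre duality $V^\vee=\RG(S,E\otimes Q^\vee\otimes K[2])$, and
evaluation corresponds to the unit of adjunction. So the direct image of
$\Psi(G_1)\otimes V^\vee$ on $\M$ is $\Phi(\mathcal RG_1)$, and
\[\RG(\M\times\J^\circ,\Xi)=\mathsf C(G_2,\mathcal RG_1).\]

On $Y$ we have $\F=\Psi(G_1)\otimes\cone(\Psi(G_2)^\vee\to\Phi(G_2)^\vee)$, and the
tautological section of $V$ gives a map from the pullback of $\Xi$ to $\F$. We get a
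commutative square
\[\begin{array}{ccc}
H^i(\M\times\J^\circ,\Xi)&\longrightarrow&H^i(Y,\F)\\
\downarrow&&\downarrow\\
H^i(\M_1\times\J^\circ,\Xi)&\longrightarrow&H^i(Y_1,\F).
\end{array}\]
Let $i\leq N-\kappa$. The left map is injective, because $\M\times\J^\circ$ is
Cohen--Macaulay and we have removed a subset of codimension at least $N$. By \eqref{EN} for
$j=0,1$, the cone of the map inducing the bottom arrow is an extension of the cohomology
complexes of $\mathcal E_0[1]$ and $\mathcal E_1$. So the bottom arrow is injective by
Proposition \ref{lefschetz}. The top right group is zero by Proposition \ref{vanish}.
Hence $\mathsf C(G_2,\mathcal RG_1)$ is negligible.

Now $\mathsf C(G_2,\mathcal RG_1)=\RG(\mathcal Q\otimes(G_1\boxtimes G_2^\vee))$ for a fixed
quasi-coherent complex $\mathcal Q$ on $S\times S$, namely the convolution of $\cone(\eta)$
with the kernel of $\mathcal R$. Choose a finite map $S\to\P^2$ given by sections of $H$.
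Beilinson's resolution on $\P^2\times\P^2$, together with our nine choices of $(G_1,G_2)$,
shows that $\mathcal Q$ is negligible. Therefore $\mathsf C(\O_x,\mathcal R\O_y)$ is
negligible for all $x,y$. It remains to show that the unit $\O_y\to\mathcal R\O_y$ splits.

The system $B$ is very ample, so there is a smooth $C\in B$ through $y$. Let
$\iota:C\to S$ be the inclusion, $X\subset\J^\circ$ the Jacobian of $C$, and $\Psi_X$ the
restriction of $\Psi$ to $X$. The unit $f:\O_y\to\Psi_X^R\Psi_X\O_y$ factors through
$\mathcal R\O_y$, so it suffices to split $f$. Let $w$ generate $\Ext^2_S(\O_y,\O_y)$. By
Serre duality, $f$ splits if $f\circ w\neq0$, that is, if $\Psi_X(w)\neq0$.

We have $\iota^*\O_y=\O_y\oplus\O_y[1]$. Also $\iota^*w\neq0$, because
$\O_y\to\iota_*\iota^*\O_y$ splits. Since $C$ is a smooth curve, the only possible component
of $\iota^*w$ is a generator of $\Ext^1_C(\O_y,\O_y)=T_yC$. The Poincar\'e bundle maps this
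space to $H^1(\O_X)$ by the differential of the Abel--Jacobi embedding, which is injective.
So $\Psi_X(w)\neq0$.
\end{proof}

\begin{remarks}
(i) Some lower bound on $c$ is necessary, even on $\P^2$ \cite{Re}, \cite{BB}. We have not
tried to make $c_0$ effective, and we make no claim about all degrees at once for fixed $c$.

(ii) The hypothesis $r\geq2$ was used several times, most notably in the inequality
$r\ell-1>0$ of Lemma \ref{flop}. For rank one see \cite{KS}, \cite{BFR}, \cite{BFK}.
\end{remarks}

For the applications, suppose that all sheaves in $\M$ are stable, as happens when
$\Lambda\cdot H$ is prime to $r$. Then $\M$ is a $\gm$-gerbe over the projective moduli space
$M$, which may be singular. Let $T^i_M=\Ext^i(\mathbb L_M,\O_M)$ be its tangent cohomology.

\begin{cor}\label{tangentcoh}
For fixed $i$ and $c\gg0$,
\[T^i_M\simeq\bigoplus_{p+q=i}H^p(T_S)\otimes H^q(\O_M)\ \oplus
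\bigoplus_{p+q=i-1}H^p(\wedge^2T_S)\otimes H^q(\O_M).\]
In particular $H^0(T_M)=H^0(T_S)$.
\end{cor}
\begin{proof}
By (A), the tangent complex of $M$ is $\RHom_S(E,E)_0[1]$. So $T^i_M$ is the quotient of
$\Ext^{i+1}_{S\times\M}(E,E)$ by the scalars $H^{i+1}(\O_{S\times M})$. Now apply Theorem
\ref{main} and the Hochschild--Kostant--Rosenberg decomposition
$HH^p(S)=\bigoplus_jH^{p-j}(\wedge^jT_S)$, in which the summand $j=0$ acts by scalars.
\end{proof}

For a K3 surface this gives the familiar value $\dim T^1_M=20+1$. At the other extreme we
obtain Fantechi's theorem in higher rank.

\begin{cor}\label{general}
Suppose $H^0(T_S)=H^0(K^{-1})=0$, as is the case when $S$ is of general type. Then for
$c\gg0$ the Kuranishi spaces of $S$ and $M$ are isomorphic, as possibly nonreduced germs.
\end{cor}
\begin{proof}
The line bundle $\Lambda$ need not extend to a deformation of $S$, but the $\mu_r$-gerbe of
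its $r$-th roots extends uniquely to every infinitesimal one. Tensoring with the inverse of
the tautological root identifies $M$ with a moduli space of twisted sheaves with trivial
determinant on this gerbe. Given a deformation of $S$ over an Artinian dg algebra, form the
relative derived moduli space of such sheaves. By (A) its derived central fibre is $M$.
In particular it is flat when the base is an ordinary Artin ring. We obtain a morphism of
formal moduli problems $\Def_S\to\Def_M$.

Its differential sends $\xi\in H^p(T_S)$ to the traceless part of the contraction of $\xi$
with the Atiyah class of $E$ (compare \cite{HT}). This is the inclusion of $H^p(T_S)$ in
Corollary \ref{tangentcoh}. It is bijective for $p=1$ and injective for $p=2$. So the
morphism of classical deformation functors is smooth and bijective on tangent spaces. It
therefore identifies the complete local rings of the two Kuranishi spaces, and Artin
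approximation gives an isomorphism of germs.
\end{proof}

Finally let $S$ be a rational surface with a nonzero Poisson structure. Then $M$ is smooth
and Poisson \cite{Bo}. There is a tilting bundle on $S$ \cite{HP}, so $D^b(S)\simeq D^b(A)$
for a finite-dimensional algebra $A$. By a noncommutative deformation of $S$ we mean a
deformation of $A$.

\begin{cor}\label{poisson}
Let $S$ be a rational Poisson surface and $c\gg0$. Then $M$ and $A$ have isomorphic
miniversal deformation spaces, and every infinitesimal deformation of $M$ is a moduli space
of objects on a noncommutative deformation of $S$. If $H^1(K^{-1})=0$, for instance if $S$
is a del Pezzo surface, then the deformation space of $M$ is smooth of dimension
$h^1(T_S)+h^0(K^{-1})$.
\end{cor}
\begin{proof}
Here $H^1(\O_S)=H^2(\O_S)=0$, and $\Ext^2(E,E)=0$ for every $E\in M$. So $\M$ is open in the
derived stack of perfect $A$-modules \cite{TV}. Forming this stack in families and
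rigidifying by scalars gives a morphism $\Def_A\to\Def_M$. Its differential is the
characteristic map \cite{Lo} from $HH^{p+1}(A)=HH^{p+1}(S)$ to $T^p_M$, which is the map of
Theorem \ref{main}.

The cohomology of $M$ is generated by the K\"unneth components of the universal Chern
classes \cite{Be}, \cite{Ma}. These have even degree, so $H^1(\O_M)=0$. Thus the differential
is bijective for $p=1$ and injective for $p=2$. The morphism is therefore smooth and
bijective on tangent spaces, which gives the first two assertions. The last one follows
because $HH^3(S)=H^2(T_S)\oplus H^1(K^{-1})$, and $H^2(T_S)=0$ on a rational surface.
\end{proof}

\end{document}
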